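\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Area}{\operatorname{Area}}

\begin{document}

\title[Two-generator Kleinian groups of infinite covolume]
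{Classification of two-generator Kleinian groups of infinite covolume without small torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the two-generator Kleinian groups of infinite covolume without small torsion, together with their generating pairs, by proving a sharp form of Bers' area inequality for groups with torsion and determining when equality holds.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The attempt to list the Kleinian groups generated by two elements goes back to Riley's work on knot groups. Pairs of elements of $\PSL(2,\CC)$ depend on three complex parameters up to conjugation, and classifications have been obtained on various slices of this space. For two parabolic generators, Adams \cite{Adams} showed that the non-free torsion-free groups are the hyperbolic $2$-bridge link groups. Akiyoshi, Ohshika, Parker, Sakuma and Yoshida \cite{AOPSY} proved Agol's announcement that the only other non-free groups are the Heckoid groups of Riley \cite{Riley} and Lee--Sakuma \cite{LS}. The parabolic generating pairs of these groups are listed in \cite{ALSS}. Recently Martin and Schillewaert \cite{MS} treated two elliptic generators of even order. Other slices were studied by Klimenko and Kopteva \cite{KK}, by Maclachlan and Martin \cite{MM}, and by Elzenaar \cite{Elzenaar}.

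The method of \cite{Adams, AOPSY, MS} is to turn both generators into involutions by a surgery, and it is not available when a generator is loxodromic. In this paper we allow arbitrary generators, and we study the groups of infinite covolume. Such a two-generator group is free if it is torsion-free and non-elementary, so the question is which relations torsion can produce. We show that, when the torsion is not small, Riley's construction of the Heckoid groups accounts for all of them.

\begin{theorem}\label{main}
There is a universal constant $C$ with the following property. Let $\Gamma$ be a non-elementary Kleinian group of infinite covolume, such that every edge of the singular set of $\HH^3/\Gamma$ has weight at least $2C$. Then $\Gamma$ is generated by two elements if and only if it is a generalised Heckoid group of genus $2$.
\end{theorem}

Let us explain the terms. The {\it weight} of a singular edge is the order of its local group. A {\it generalised Heckoid orbifold of genus $r$} is obtained from a handlebody $V$ of genus $r$ by attaching singular $2$-handles $D^2(n_i)\times I$ along disjoint simple loops $c_1,\dots,c_k$ in $\partial V$, where $k\ge 0$. A Kleinian group which uniformises the interior of such an orbifold is a {\it generalised Heckoid group of genus $r$}. Thus every two-generator group as in Theorem \ref{main} has a presentation
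\[
\langle a,b \mid c_1^{n_1},\dots,c_k^{n_k}\rangle\qquad(0\le k\le 3),
\]
in which the words $c_i$ are represented by disjoint simple loops on the boundary of the genus $2$ handlebody. The systems of loops which occur are determined in Section \ref{sec:Heckoid}.

Theorem \ref{main} is a consequence of a result on groups with any number of generators and arbitrary torsion. Let $\Gamma$ be a finitely generated non-elementary Kleinian group. Then $\HH^3/\Gamma$ is the interior of a compact orbifold $\OO$ \cite[Theorem 5.1]{AOPSY}. We write $\chi(\Gamma)=\chi(\OO)=\frac12\chi(\partial\OO)$ for its orbifold Euler characteristic, which is negative precisely when $\Gamma$ has infinite covolume. The conformal boundary $\Omega(\Gamma)/\Gamma$ has area at most $-4\pi\chi(\Gamma)$, with equality if $\Gamma$ is geometrically finite. Bers' inequality \cite{Bers} bounds this area by $4\pi(r-1)$ when $\Gamma$ has $r$ generators. By a {\it singular arc} we mean a component of the singular set of $\OO$ which is an arc with both endpoints in $\partial\OO$.

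\begin{theorem}\label{main-Bers}
Let $\Gamma$ be a non-elementary Kleinian group generated by $r$ elements, and let $n_1,\dots,n_k$ be the weights of those singular arcs which have weight at least $Cr$. Then
\[
-\chi(\Gamma)\le r-1-\sum_{i=1}^k\frac1{n_i}.
\]
Equality holds if and only if the exterior of these arcs is a handlebody of genus $r$ with empty singular set. In that case $\Gamma$ is a generalised Heckoid group of genus $r$.
\end{theorem}

\begin{corollary}\label{cor}
Let $\Gamma$ be a non-elementary Kleinian group generated by $r$ elements. Then $\Gamma$ is a generalised Heckoid group of genus $r$ if one of the following holds.
\begin{enumerate}
\item Every component of the singular set which meets $\partial\OO$ is an arc of weight at least $Cr$, and $-\chi(\Gamma)>r-2$.
\item Every finite subgroup of $\Gamma$ is cyclic, and the area of $\Omega(\Gamma)/\Gamma$ exceeds $4\pi(r-1)-\epsilon_r$. Here $\epsilon_r>0$ depends only on $r$.
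\end{enumerate}
\end{corollary}

We also determine all generating tuples of minimal size. A {\it power move} on a tuple replaces an entry $g$ of finite order by another generator of $\langle g\rangle$.

\begin{theorem}\label{main-tuples}
Let $\Gamma$ be a generalised Heckoid group of genus $r\ge2$ whose weights are at least $Cr$.
\begin{enumerate}
\item Every generating $r$-tuple of $\Gamma$ is obtained from the image of a free basis of $\pi_1(V)$ by Nielsen moves and power moves.
\item If no $c_i$ represents a member of a free basis of $\pi_1(V)$, then $\Gamma$ has exactly one Nielsen class of generating $r$-tuples.
\end{enumerate}
\end{theorem}

For $r=2$ and a single loop, the conclusion is known for all weights, by Pride's theorem on one-relator groups with torsion \cite{Pride}. By contrast, every hyperbolic $2$-bridge knot group has infinitely many Nielsen classes of generating pairs \cite{HW}.

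These results fall short of a classification of all two-generator Kleinian groups, because they classify neither the lattices nor the groups with small torsion. In particular, they do not contain the theorem of \cite{AOPSY}. Some restriction on torsion is necessary in Theorem \ref{main}: the Fuchsian group of signature $(0;2,2,2,q)$ with $q\ge 3$ odd is generated by two elements, and it has four singular arcs. The constant $C$ is computable from the proof, but we have not tried to make it small.

\medskip
The sections are arranged as follows. Section \ref{sec:Heckoid} describes the generalised Heckoid orbifolds. In Section \ref{sec:drilling}, we turn the singular arcs into rank one cusps, and we state the key result (Theorem \ref{thm:lifting}): a generating tuple lifts to the drilled orbifold, up to adjoining roots of meridians. In Section \ref{sec:basic}, we collect facts about the positions of parabolic fixed points as seen from a cusp. In Section \ref{sec:bounded}, we show that a subgroup with few generators cannot wind far around a cusp without containing a power of its meridian (Proposition \ref{prop:bounded}). Section \ref{sec:outline} outlines the proof of Theorem \ref{thm:lifting}, and Section \ref{sec:lifting} carries it out. The results above are deduced in Section \ref{sec:equality}.

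\begin{notation}
(1) Orbifolds are orientable, $\pi_1$ is the orbifold fundamental group, and $|X|$ is the underlying space of an orbifold $X$. The free group of rank $r$ is denoted by $F_r$.

(2) A subset of $\CC$ is {\it $R$-connected} if any two of its points are joined by a finite sequence of its points in which consecutive terms are at distance at most $R$.
\end{notation}

\section{Generalised Heckoid orbifolds}\label{sec:Heckoid}

Let $V$ be a handlebody of genus $r\ge2$, let $c_1,\dots,c_k$ be disjoint simple loops in $\partial V$, and let $P$ be their regular neighbourhood in $\partial V$. We say that the system of loops is {\it admissible} if no $c_i$ bounds a disc in $V$, and every properly embedded annulus in $V$ bounded by essential loops of $P$ is parallel into $P$.

\begin{proposition}
Suppose $n_i\ge4$ for all $i$. Then the interior of the generalised Heckoid orbifold determined by the loops $c_i$ and the weights $n_i$ admits a complete hyperbolic structure if and only if the system of loops is admissible.
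\end{proposition}

\begin{proof}
We may assume $k\ge1$. Since the weights are at least $4$, a closed orientable $2$-suborbifold with non-negative Euler characteristic is a non-singular torus or a sphere with at most two cone points. After an isotopy, it meets $V$ in a torus, a sphere, a disc or an annulus, whose boundary consists of essential loops of $P$. Conversely, such discs and annuli cap off to suborbifolds of this kind. Since $V$ is irreducible, admissibility is equivalent to the condition that there is no bad $2$-suborbifold and every spherical $2$-suborbifold bounds a discal $3$-orbifold. This condition is necessary for hyperbolicity. It is also sufficient, by the orbifold theorem \cite{BLP}, because every torus in $V$ is compressible and the boundary of the orbifold has negative Euler characteristic.
\end{proof}

The loops of an admissible system are essential and mutually non-parallel in $\partial V$. Hence the non-free two-generator groups in Theorem \ref{main} fall into the following six families.

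\begin{center}
\begin{tabular}{c|c|l}
$k$ & separating loop & $\partial\OO$\\ \hline
$1$ & none & $T^2(n_1,n_1)$\\
$1$ & $c_1$ & $T^2(n_1)\sqcup T^2(n_1)$\\
$2$ & none & $S^2(n_1,n_1,n_2,n_2)$\\
$2$ & $c_1$ & $T^2(n_1)\sqcup S^2(n_1,n_2,n_2)$\\
$3$ & none & $S^2(n_1,n_2,n_3)\sqcup S^2(n_1,n_2,n_3)$\\
$3$ & $c_1$ & $S^2(n_1,n_2,n_2)\sqcup S^2(n_1,n_3,n_3)$
\end{tabular}
\end{center}

\noindent
The Heckoid groups of integral index in \cite{AOPSY} belong to the first two families.

\section{Drilling singular arcs}\label{sec:drilling}

{\it In Sections \ref{sec:drilling}--\ref{sec:lifting}, $\Gamma$ is a finitely generated non-elementary Kleinian group, and a non-empty family of singular arcs of $\OO$ with weights at least $7$ is fixed.} Let $\EE$ be the exterior of these arcs. Put $G=\pi_1(\EE)$, and let $K$ be the kernel of the natural epimorphism $G\to\Gamma$.

\begin{proposition}\label{prop:drill}
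The group $G$ is realised as a geometrically finite Kleinian group of infinite covolume, in which every meridian of a drilled arc is parabolic and generates the stabiliser of its fixed point.
\end{proposition}

\begin{proof}
The arcs lift to a locally finite family $\mathcal A$ of disjoint geodesics in $\HH^3$. The stabiliser in $\Gamma$ of each of them is a finite group of rotations about it. The group $K$ is the fundamental group of the complement of these geodesics. By exhausting $\HH^3$ by concentric balls, we see that the complement is irreducible, and that $K$ is free, with a basis consisting of one meridian of each member of $\mathcal A$.

Let $\Gamma_0$ be a torsion-free normal subgroup of finite index in $\Gamma$. Let $G_0<G$ be its inverse image, and let $N$ be the corresponding manifold cover of $\EE$. Let $Q\subset\partial N$ be the union of the annuli around the drilled arcs and of the tori coming from the rank two cusps of $\Gamma_0$. The drilled arcs do not meet these tori, because their weights are at least $7$. We check that $(N,Q)$ is a pared manifold, using two observations.

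(a) No element $g\in G_0-K$ commutes with a nontrivial element $k\in K$. For, the leading term of $k$ in the lower central series of $K$ is a non-zero element of some tensor power of $H_1(K)=\bigoplus_{\mathcal A}\ZZ$. If $g$ commuted with $k$, it would preserve the finite subset of $\mathcal A$ involved in this term. This is impossible, since the image of $g$ in $\Gamma_0$ has infinite order.

(b) The inverse image in $G_0$ of a rank two cusp subgroup of $\Gamma_0$ is the free product of the corresponding torus group and a free group. This is seen by exhausting $\HH^3$ by horoballs centred at the cusp.

By (a) and (b), every non-cyclic abelian subgroup of $G_0$ is conjugate into a torus group of $Q$. Moreover, the stabilisers of two distinct components of the inverse image of $Q$ in the universal cover of $N$ intersect trivially. For two components lying over annuli, this follows from the description of the basis of $K$. For two components lying over tori, it follows from (b). In the remaining case, it holds because the torus groups meet $K$ trivially. Thus $(N,Q)$ is pared.

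By Thurston's uniformisation theorem \cite{Morgan}, $(N,Q)$ has a geometrically finite hyperbolic structure. By the Ahlfors--Bers theory, we may choose it so that the conformal structure on $\partial N-Q$ is invariant under the finite group $G/G_0$. Then every covering transformation is homotopic to an orientation-preserving isometry, by Marden's isomorphism theorem \cite{Marden}. So the holonomy of $G_0$ extends to $G$. The kernel of the extension injects into $\Gamma$ and centralises $\Gamma_0$, and hence it is trivial. The image is a finite extension of $G_0$. It is therefore geometrically finite and of infinite covolume, and the meridians are parabolic.

Finally, let $m$ be a meridian of an arc of weight $n$, and suppose $g\in G$ fixes the fixed point of $m$. The element $gm^ng^{-1}\in K$ commutes with $m^n$, which belongs to a basis of $K$. So it equals $m^{\pm n}$. Thus $g$ preserves the corresponding member of $\mathcal A$, and so $g\in\langle m\rangle K$. Since the normaliser of $\langle m^n\rangle$ in $K$ is $\langle m^n\rangle$, we have $g\in\langle m\rangle$.
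\end{proof}

We fix such a realisation of $G$. By a theorem of Thurston \cite[Proposition 7.1]{Morgan}, every finitely generated subgroup of $G$ is geometrically finite.

\begin{notation}
Let $\PP\subset\hat\CC$ be the set of fixed points of the meridians of the drilled arcs. For $p\in\PP$, let $m_p$ be a generator of $\Stab_G(p)$, let $n_p$ be the weight of the corresponding arc, and put $t_p=m_p^{n_p}$. Thus $K$ is generated by the elements $t_p$, and
\begin{equation}\label{eq:K}
K\cap\Stab_G(p)=\langle t_p\rangle.
\end{equation}
\end{notation}

\begin{definition}
A {\it root extension} of a subgroup $H<G$ is a subgroup obtained from $H$ by finitely many steps of the following kind: replace $A$ by $\langle A,t_p\rangle$, where $p\in\PP$ and $A\cap\langle m_p\rangle\ne1$.
\end{definition}

Each step adjoins a root of a parabolic element of $A$. If $A$ is a root extension of $H$ and $H<H'$, then $\langle A,H'\rangle$ is a root extension of $H'$. In particular, the root extensions of $H$ form a directed family. We denote their union by $\hat H$. Note that $\hat H\subset HK$, and that $\hat H$ contains $t_p$ whenever it meets $\langle m_p\rangle$ nontrivially. Root extensions are a rank one counterpart of the Dehn extensions of Agol and Liu \cite{AL}.

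\begin{theorem}\label{thm:lifting}
There is a universal integer $C\ge7$ with the following property. If all drilled arcs have weight at least $Cr$, then every epimorphism $\varphi:F_r\to\Gamma$ lifts to a homomorphism $\psi:F_r\to G$ such that $G$ is a root extension of $\psi(F_r)$.
\end{theorem}

The next lemma says that Bers' cohomological argument \cite{Bers} is not affected by root extensions.

\begin{lemma}\label{lem:Bers}
Let $A$ be a non-elementary Kleinian group obtained from a subgroup with $r$ generators by adjoining roots of parabolic elements finitely many times. Let $X$ be a compact $3$-orbifold with a finite manifold cover, such that $\pi_1(X)\cong A$. Then $-\chi(X)\le r-1$. If equality holds, then $\partial X$ has no cone points.
\end{lemma}

\begin{proof}
Let $\nu_1,\dots,\nu_l$ be the orders of the cone points of $\partial X$, and let $q\ge2$ be a common multiple of them. Let $\Pi$ be the irreducible representation of $\PSL(2,\CC)$ of dimension $d=2q-1$. A cocycle $z:A\to\Pi$ satisfies $z(g^e)=(1+g+\dots+g^{e-1})z(g)$, and the operator in parentheses is invertible if $g$ is parabolic. So $z$ is determined by its values on the $r$ original generators. Since $\Pi^A=0$, we obtain $\dim H^1(A;\Pi)\le(r-1)d$.

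Since $\Pi$ is self-dual, Poincar\'e duality gives $\dim H^1(A;\Pi)\ge\frac12\dim H^1(\partial X;\Pi)$. (Apply duality in a finite regular manifold cover, and take invariants.) The fixed subspace of a rotation of order $\nu_j$ has dimension $2q/\nu_j-1$. Computing the Euler characteristic of $\partial X$ with coefficients in $\Pi$, we get
\begin{align*}
\dim H^1(\partial X;\Pi)
&\ge -d\,\chi(|\partial X|)+\sum_j\Bigl(d-\frac{2q}{\nu_j}+1\Bigr)\\
&=-2d\,\chi(X)+\sum_j\Bigl(1-\frac1{\nu_j}\Bigr).
\end{align*}
Both assertions follow.
\end{proof}

\section{Basic facts concerning parabolic fixed points}\label{sec:basic}

For $p\in\PP$, let $\pi_p$ be a M\"obius transformation which sends $p$ to $\infty$ and conjugates $m_p$ to $z\mapsto z+1$. Put $d_p(x,y)=|\pi_p(x)-\pi_p(y)|$ for $x,y\ne p$. For a subset $Z\subset\hat\CC$, we abbreviate $\pi_p(Z-\{p\})$ to $\pi_p(Z)$. We write $d_p(Z,Z')$ for the infimum of the distances between points of $\pi_p(Z)$ and points of $\pi_p(Z')$.

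Let $B_p$ be the open horoball at $p$ which is bounded by the horosphere of height $1$ in the coordinate $\pi_p$. By the Shimizu--Leutbecher lemma, these horoballs are mutually disjoint. For $p\ne q$, define $\lambda(p,q)\ge1$ by requiring that $2\log\lambda(p,q)$ is the distance between $B_p$ and $B_q$ (cf.\ \cite{Penner}). In the coordinate $\pi_p$, the horoball $B_x$ has Euclidean diameter $\lambda(p,x)^{-2}$. Hence, for three distinct points of $\PP$, we have
\begin{gather}
d_p(x,y)=\frac{\lambda(x,y)}{\lambda(p,x)\lambda(p,y)},\label{eq:lambda}\\
d_p(q,x)\,d_q(p,x)=\lambda(p,q)^{-2}\le1.\label{eq:Behrstock}
\end{gather}
The second formula is an exact form of the Behrstock inequality, and the next two lemmas are of a kind familiar from the theory of projection complexes \cite{BBF}.

We call a pair $(x,y)$ of distinct points of $\PP$ {\it low} if $d_p(x,y)\le8$ for all $p\in\PP-\{x,y\}$.

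\begin{lemma}\label{lem:low}
Any two points of $\PP$ are joined by a finite sequence in $\PP$ whose consecutive terms form low pairs.
\end{lemma}

\begin{proof}
If $d_p(x,y)>8$, then $\lambda(x,p)$ and $\lambda(p,y)$ are less than $\lambda(x,y)/8$, by \eqref{eq:lambda}. Since $\lambda\ge1$, the lemma follows by induction.
\end{proof}

\begin{lemma}\label{lem:zigzag}
Let $x_0,\dots,x_{k+1}$ be points of $\PP$, such that consecutive points are distinct and $d_{x_i}(x_{i-1},x_{i+1})\ge8$ for $1\le i\le k$. Then the following hold.
\begin{enumerate}
\item The points are mutually distinct.
\item For any other point $p\in\PP$, there is an index $i$ such that
\[
d_p(x_0,x_{k+1})\le d_p(x_{i-1},x_i)+2.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For $1\le i\le k$, say that a point $q\in\PP-\{x_i\}$ is {\it behind} $x_i$ if $d_{x_i}(q,x_{i+1})\ge4$. In that case $q\ne x_{i+1}$, and $d_{x_{i+1}}(q,x_i)\le1/4$ by \eqref{eq:Behrstock}. So $q$ is behind $x_{i+1}$ if $i<k$. Since $x_{i-1}$ is behind $x_i$, we obtain (1), and also $d_{x_i}(x_0,x_{i-1})\le1/4$ for $1\le i\le k$. By symmetry, $d_{x_i}(x_{i+1},x_{k+1})\le1/4$.

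Let $i$ be the least index such that $p$ is behind $x_i$, and put $i=k+1$ if there is none. If $i\le k$, then $d_{x_i}(p,x_{k+1})\ge3$, and so $d_p(x_i,x_{k+1})\le1$. If $i\ge2$, then $d_{x_{i-1}}(p,x_{i-2})\ge4$, and in the same way $d_p(x_0,x_{i-1})\le1$. This proves (2).
\end{proof}

If $y,y'\in\PP$ are in the same $K$-orbit, let $s(y,y')$ be the least $s$ such that $y'=u_s\cdots u_1y$, where each $u_i$ is a power of some $t_p$. The following is a lemma of Greendlinger type (cf.\ \cite{DGO}). We need constants which do not depend on $G$, and we obtain them by the cusp area argument of Agol \cite{Agol}.

\begin{lemma}\label{lem:shorten}
Suppose that all drilled arcs have weight at least $n$. If $y\ne y'$ are in the same $K$-orbit, then there are $p\in\PP-\{y,y'\}$ and $u\in\langle t_p\rangle$ such that
\[
d_p(y,y')\ge\frac{n-2\pi}6\qquad\text{and}\qquad s(y,uy')<s(y,y').
\]
\end{lemma}

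\begin{proof}
Take a shortest expression $y'=u_s\cdots u_1y$ with $u_i\in\langle t_{p_i}\rangle$, and put $y_i=u_i\cdots u_1y$. By minimality, the points $y_0,\dots,y_s$ are distinct, and $p_i\ne y_{i-1},y_i$. Assemble the ideal triangles $(y_{i-1},p_i,y_i)$, $1\le i\le s$, and $(y_0,y_{i-1},y_i)$, $2\le i\le s$, into an abstract ideal polygon. Glue the two sides at $p_i$ by $u_i$. The result is a hyperbolic surface $S$ of area $(2s-1)\pi$. It is a disc with $s$ cusps, bounded by a single complete geodesic.

Regard its universal cover $\tilde S$ as a convex subset of $\HH^2$. There is a natural $1$-Lipschitz map $f:\tilde S\to\HH^3$, equivariant with respect to a homomorphism $\rho:\pi_1(S)\to K$. Each ideal vertex $\xi$ of $\tilde S$ has a horodisc $B_\xi\subset\HH^2$ which agrees with $f^{-1}(B_{f(\xi)})$ near $\xi$ in each triangle at $\xi$. Define $\lambda_S$ by using the signed distances between these horodiscs. Then $\lambda_S(\xi,\eta)\ge\lambda(f(\xi),f(\eta))$ whenever $f(\xi)\ne f(\eta)$, with equality for the sides of the triangles.

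We claim that the horodiscs at the lifts of the $s$ cusps are mutually disjoint. If not, shrink them simultaneously until they are disjoint but two of them, $B_\xi$ and $B_\eta$, are tangent. The geodesic from $\xi$ to $\eta$ then projects to a simple arc $\alpha$ in $S$. Since $\lambda_S(\xi,\eta)<1$, we have $f(\xi)=f(\eta)=q$ for some $q\in\PP$. Thus $\rho$ maps the fundamental group of a neighbourhood of $\alpha$ and its end cusps into $\langle t_q\rangle$, by \eqref{eq:K}. The outer boundary of this neighbourhood is a simple loop which encloses at least two cusps. Using this loop in place of those cusps, we obtain an expression for $y'$ with fewer than $s$ factors, a contradiction.

Normalise a lift $\xi$ of a cusp to be $\infty$, with $\partial B_\xi$ at height $1$. Its stabiliser in $\pi_1(S)$ is generated by a translation of length at least $n$, and $\tilde S$ is the complement of a family of half-discs. Call the half-discs of diameter greater than $2$ {\it large}. Let $\Delta$ be the sum of the diameters of the large half-discs, taken over all $s$ cusps and modulo their stabilisers. By the claim,
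\[
sn-\Delta\le\Area(S)=(2s-1)\pi.
\]
The vertical rays from the tops of the large half-discs lie in the horodiscs, and so they project to disjoint simple arcs in $S$. Their doubles are disjoint simple geodesics joining cusps of a sphere with $2s+1$ cusps. Hence there are at most $6s-3$ of them, and some large half-disc has diameter at least $(n-2\pi)/6$.

After applying a covering transformation, we may assume that $f$ maps the endpoints of this half-disc to $y$ and $y'$. Let $\xi$ be the corresponding lift of a cusp, and put $p=f(\xi)$. The vertical ray projects to a simple arc from the boundary to the cusp. So the boundary loop of $S$ is a product $\gamma_1\cdots\gamma_s$ of peripheral elements, where $\gamma_1$ fixes $\xi$. Thus $y'=\rho(\gamma_1)\cdots\rho(\gamma_s)y$, and $u=\rho(\gamma_1)^{-1}\in\langle t_p\rangle$ satisfies $s(y,uy')<s$. The minimality of $s$ implies $p\ne y,y'$. Finally, the diameter of the half-disc is given by \eqref{eq:lambda} with $\lambda_S$ in place of $\lambda$, and so it is at most $d_p(y,y')$.
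\end{proof}

\section{Bounded projections for subgroups with few generators}\label{sec:bounded}

The following proposition is the reason why the constant in Theorem \ref{thm:lifting} does not depend on the group.

\begin{proposition}\label{prop:bounded}
There is a universal constant $C_1$ with the following property. Let $r\ge2$, and let $A$ be a root extension of a subgroup of $G$ with at most $r$ generators. Let $E\subset\PP$ consist of at most $12r$ points, and let $p\in\PP$ satisfy $A\cap\langle m_p\rangle=1$. If $W=\pi_p(AE)$ is $36$-connected, then $\diam W\le C_1r$.
\end{proposition}

\begin{proof}
We work in the coordinate $\pi_p$, and put $R=36$. Since $A$ is geometrically finite, each of its limit points is conical or is a parabolic fixed point of $A$. The point $p=\infty$ is neither, so it lies in $\Omega(A)$. Hence $W$ is bounded. We may assume $\diam W>8R$.

Give $\Omega'=\Omega(A)-AE$ its Poincar\'e metric. Each deleted orbit lowers the Euler characteristic of the quotient by at most $1$. So, by Lemma \ref{lem:Bers} and the Gauss--Bonnet theorem,
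\begin{equation}\label{eq:area}
\Area(\Omega'/A)\le4\pi(r-1)+24\pi r.
\end{equation}
This also holds if $A$ is elementary, because then $\chi(\Omega(A)/A)\ge0$.

Every nontrivial $g\in A$ has an isometric disc $I(g)$ of radius at most $1$, by the Shimizu--Leutbecher lemma. Some point of $W$ lies outside $I(g^{-1})$, and its image by $g^{-1}$ is a point of $W$ in $I(g)$. Thus the set $U$ of points of $\CC$ at distance greater than $2$ from $W$ is disjoint from all isometric discs. It follows that $U\subset\Omega'$, and that $U$ injects into $\Omega'/A$.

Choose two points of $W$ at distance $\delta>8R$, and apply a Euclidean motion so that they become $0$ and $\delta$. For $x\in[0,\delta]$, slide a disc of radius $R$ with centre on the line $\operatorname{Re}z=x$ down from infinity, until it first touches the closure of $W$. This must happen, because $W$ is $R$-connected. Let $\zeta$ be the centre at that moment, and let $D_x\subset U$ be the open unit disc about $\zeta$.

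Choose $w_1\in W$ within distance $R+1$ of $\zeta$. Some point of $W$ is at distance more than $4R$ from $w_1$, and so there are $w_2,w_3\in W$ with
\[
R\le|w_2-w_1|\le2R,\qquad 3R\le|w_3-w_1|\le4R.
\]
The Poincar\'e metric of $\Omega'$ dominates that of $\hat\CC-\{w_1,w_2,w_3\}$. Up to translation, the configurations $(\zeta,w_1,w_2,w_3)$ lie in a fixed compact set of quadruples of distinct points. So the Poincar\'e area of $D_x$ is at least a universal constant $\alpha>0$. The discs $D_x$ with $x=0,2,4,\dots$ are disjoint, and hence $\alpha\delta/2\le\Area(\Omega'/A)$. Together with \eqref{eq:area}, this proves the proposition.
\end{proof}

The connectivity hypothesis will be supplied by the following notion.

\begin{definition}
Let $A<G$, and let $S\subset\PP$ be a finite set such that $AS$ has at least two points. The pair $(A,S)$ is {\it tight} if $\pi_p(AS)$ is $8$-connected for every $p\in\PP$ with $A\cap\langle m_p\rangle=1$.
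\end{definition}

\begin{lemma}\label{lem:glue}
Let $(A,S)$ and $(A',S')$ be tight pairs.
\begin{enumerate}
\item If $B$ is a root extension of $A$, then $(B,S)$ is tight.
\item Let $B=\langle A,A'\rangle$, or let $B=\langle A,g\rangle$ where $(A',S')=(gAg^{-1},gS)$. Suppose there is $x\in AS\cap A'S'$ such that $B\cap\langle m_x\rangle\ne1$ or $d_x(AS,A'S')<8$. Then $(B,S\cup S')$ is tight.
\end{enumerate}
\end{lemma}

\begin{proof}
In each case, let $p\in\PP$ satisfy $B\cap\langle m_p\rangle=1$.

(1) We may assume $B=\langle A,t_q\rangle$, where $A\cap\langle m_q\rangle\ne1$. For every $b\in B$, the set $\pi_p(bAS)$ is $8$-connected. The sets $bAS$ and $bt_q^{\pm1}AS$ both accumulate at $bq$, which differs from $p$. So the union of their images is $8$-connected. Since $A$ and $t_q$ generate $B$, the assertion follows.

(2) Similarly, it suffices to show that $d_p(bAS,bA'S')<8$ for all $b\in B$. If $bx\ne p$, then both images contain $\pi_p(bx)$. If $bx=p$, then $B\cap\langle m_x\rangle=1$, and the inequality holds by hypothesis.
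\end{proof}

\section{Outline of the proof of Theorem \ref{thm:lifting}}\label{sec:outline}

We first fix the constants.

\begin{assumption}\label{asmpt}
Put $D=C_1r+28$. Choose an integer $C\ge7$ such that, for all $r\ge2$,
\begin{equation}\label{eq:C}
\frac{Cr-2\pi}6>D+18.
\end{equation}
All drilled arcs have weight at least $Cr$, and $\varphi:F_r\to\Gamma$ is an epimorphism.
\end{assumption}

We represent a lift of $\varphi$ by a graph whose vertices are placed at parabolic fixed points, and we choose the graph to be nearly shortest. This follows the Nielsen methods of Arzhantseva--Ol'shanskii \cite{AO} and Kapovich--Weidmann \cite{KW}, and the use of minimal carrier graphs by Souto \cite{Souto}. The proof then has three steps.

\begin{enumerate}
\item We cut the graph at the cusps into tight pieces, with as few cuts as possible. By Proposition \ref{prop:bounded}, a piece looks small from every cusp $p$ such that its group contains no nontrivial power of $m_p$ (Lemma \ref{lem:piece}).
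\item Two pieces which meet at a cusp $x$ look far apart from $x$, even after one of them is moved by a power of $t_x$. Otherwise we could change the lift of $\varphi$ and undo a cut (Lemma \ref{lem:separate}).
\item Lemmas \ref{lem:zigzag} and \ref{lem:shorten} show that such a configuration can generate $\Gamma$ only if there are no cuts and the group of the single piece is all of $G$.
\end{enumerate}

\section{Proof of Theorem \ref{thm:lifting}}\label{sec:lifting}

We work under Assumption \ref{asmpt}.

\begin{definition}
A {\it carrier} is a finite connected graph $X$, with a point $p_v\in\PP$ for each vertex $v$ and a label $g_e=g_{\bar e}^{-1}\in G$ for each oriented edge $e$, satisfying the following condition. Let $\psi:\pi_1(X)\to G$ be the homomorphism given by multiplying labels. Then, for some identification $\pi_1(X)\cong F_r$, the composition of $\psi$ with $G\to\Gamma$ is conjugate to $\varphi$.

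An edge $e$ from $v$ to $w$ is {\it null} if $p_v=g_ep_w$, and {\it long} otherwise. The {\it cost} of $X$ is the product of the numbers $4\lambda(p_v,g_ep_w)$ over all unoriented long edges. A carrier is {\it economical} if its cost is less than twice the infimum of the costs of all carriers.
\end{definition}

Carriers exist and have cost at least $1$, so economical carriers exist. A carrier remains a carrier if a label is multiplied by an element of $K$. We may also replace $p_v$ by $hp_v$, for any $h\in G$, and adjust the labels at $v$ accordingly. This does not change the cost. In this way we can make the labels trivial on any forest, and so we can contract any forest of null edges.

Let $X$ be an economical carrier, and let $\bar X$ be obtained by contracting a maximal forest of null edges. Then $\bar X$ has no vertex of degree $1$, since deleting a long edge divides the cost by at least $4$. So $\bar X$ is the union of at most $3r-3$ {\it branches}, that is, maximal paths whose interior vertices have degree $2$. Each branch is a null loop or consists of long edges. A path with vertices $v_0,\dots,v_k$ and edges $e_1,\dots,e_k$ {\it develops} to the sequence of points $x_i=g_{e_1}\cdots g_{e_i}p_{v_i}$.

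\begin{lemma}\label{lem:branch}
Let $x_0,\dots,x_k$ be the development of a branch consisting of long edges. Then these points are distinct. Moreover, for every $p\in\PP$, the sum of the numbers $\varepsilon_i=d_p(x_{i-1},x_i)$, over the indices $i$ with $p\ne x_{i-1},x_i$, is less than $14$. Each $\varepsilon_i$ is less than $8$.
\end{lemma}

\begin{proof}
We may replace a subpath of the branch by any sequence in $\PP$ with the same endpoints, keeping the product of the labels. The cost of the new carrier is more than half of the old cost.

If $x_i=x_j$ with $i<j$, we could replace the subpath between them by a null edge, which is impossible. Inserting $p$ between $x_{i-1}$ and $x_i$ multiplies the cost by $4/\varepsilon_i$, by \eqref{eq:lambda}. So $\varepsilon_i<8$.

For $i<j$, replace $x_{i-1},\dots,x_j$ by $x_{i-1},p,x_j$. By \eqref{eq:lambda},
\[
\lambda(x_{i-1},p)\le\lambda(x_{i-1},x_i)/\varepsilon_i,\qquad
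\lambda(p,x_j)\le\lambda(x_{j-1},x_j)/\varepsilon_j.
\]
So the cost is multiplied by at most $4^{1-(j-i)}/(\varepsilon_i\varepsilon_j)$. Hence $\varepsilon_i\varepsilon_j<8\cdot4^{-|i-j|}$ for $i\ne j$. If $\varepsilon_i$ is the largest term, then $\varepsilon_j<3\cdot2^{-|i-j|}$ for $j\ne i$, and the sum is less than $8+6$.
\end{proof}

Let $J$ be a set of null edges of a carrier $X$. The components of the graph obtained by deleting the interiors of these edges are called {\it pieces}. We normalise the labels to be trivial on a spanning tree of each piece $Y$. Let $H_Y$ be the group generated by the labels in $Y$, and put $S_Y=\{p_v\mid v\in Y\}$. Note that $H_Y$ has at most $r$ generators. We call $(X,J)$ a {\it cut carrier} if the following hold.
\begin{enumerate}
\item[(i)] $X$ is economical, and every vertex is an endpoint of a long edge.
\item[(ii)] For every piece $Y$, there is a root extension $A$ of $H_Y$ such that $(A,S_Y)$ is tight.
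\end{enumerate}
By Lemma \ref{lem:glue}(1), every larger root extension then also gives a tight pair.

Cut carriers exist. To see this, start from $\bar X$ as above. Every vertex meets a long edge, because $\Gamma$ is not cyclic. Expand each vertex into a path of null edges, with one vertex for each end of a long edge, and let $J$ consist of all null edges. The pieces are then single long edges, and (ii) holds by Lemma \ref{lem:branch}.

{\it From now on, $(X,J)$ is a cut carrier for which $|J|$ is as small as possible.}

A {\it tile} is a pair $\tau=(Y,h\hat H_Y)$, where $Y$ is a piece and $h\in G$. Put $Z(\tau)=h\hat H_YS_Y\subset\PP$. The group $G$ acts on the set of tiles, and $\Stab(\tau)=h\hat H_Yh^{-1}$. Recall that $\Stab(\tau)$ either contains $t_p$ or meets $\langle m_p\rangle$ trivially.

\begin{lemma}\label{lem:piece}
If $t_p\notin\Stab(\tau)$, then $\diam\pi_p(Z(\tau))\le D$.
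\end{lemma}

\begin{proof}
We may assume $\tau=(Y,\hat H_Y)$. By (i), an interior vertex of a branch of $\bar X$ comes from a vertex or a single null edge of $X$. Cut the branches consisting of long edges at the interior vertices which come from edges in $J$, and call the resulting paths {\it segments}. Each segment lies in a piece. A segment which is neither the first nor the last in its branch contains all long edges of its piece. Hence $Y$ contains at most $6r-6$ segments. Develop each of them, and let $E\subset H_YS_Y$ be the set of the endpoints. Then $|E|\le12r$.

Let $A$ be a root extension of $H_Y$ such that $(A,S_Y)$ is tight. Every point of $AS_Y$ lies on an $A$-translate of a developed segment. By Lemma \ref{lem:branch}, this translate passes through $p$ at most once, and every point of $\pi_p(AS_Y)$ is within distance $14$ of $\pi_p(AE)$. Therefore $\pi_p(AE)$ is $36$-connected. By Proposition \ref{prop:bounded}, we have $\diam\pi_p(AS_Y)\le C_1r+28=D$. Since $\hat H_Y$ is the directed union of such groups $A$, the lemma follows.
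\end{proof}

Let $e\in J$ go from $v\in Y$ to $w\in Y'$. For $h\in G$, we say that the {\it lift} $(h,e)$ of $e$ {\it joins} the tile $(Y,h\hat H_Y)$ to the tile $(Y',hg_e\hat H_{Y'})$ {\it at} the point $hp_v=hg_ep_w$. For $x\in\PP$, let $\Sigma_x$ be the graph whose vertices are the tiles $\tau$ with $x\in Z(\tau)$, and whose edges are the lifts at $x$. The group $\langle m_x\rangle$ acts on $\Sigma_x$.

We say that two vertices $\tau$ and $\tau'$ of $\Sigma_x$ are {\it linked at $x$} if $\tau$ and $t_x^j\tau'$ lie in the same component of $\Sigma_x$ for some $j\in\ZZ$. For each fixed $x$, this is an equivalence relation.

\begin{lemma}\label{lem:separate}
{\rm(1)} If $\tau$ is an endpoint of an edge of $\Sigma_x$, then $\Stab(\tau)\cap\langle m_x\rangle=1$.

{\rm(2)} If distinct tiles $\tau$ and $\tau'$ are linked at $x$, then $d_x(Z(\tau),Z(\tau'))\ge8$.
\end{lemma}

\begin{proof}
Suppose that a lift of $e\in J$ joins tiles $\sigma$ and $\sigma'$ at $x$. Then none of the following can hold.
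\begin{enumerate}
\item[(a)] $\Stab(\sigma)\cap\langle m_x\rangle\ne1$.
\item[(b)] $d_x(Z(\sigma),Z(\sigma'))<8$.
\item[(c)] $\sigma'=m_x^i\sigma$ for some $i\in\ZZ$.
\end{enumerate}
Indeed, removing $e$ from $J$ either unites two pieces or adds a generator to one piece. In each of the three cases, Lemma \ref{lem:glue}(2) applies to sufficiently large root extensions of the groups of these pieces. (In case (c), either $i=0$ and (b) holds, or the enlarged group contains a nontrivial power of the meridian at the common point.) So $(X,J-\{e\})$ would be a cut carrier, contrary to the minimality of $|J|$. In particular, (1) holds.

We claim that (b) and (c) are also impossible if $\sigma$ is connected to $t_x^j\sigma'$, for some $j$, by a path in $\Sigma_x$ consisting of lifts of distinct edges $e_1,\dots,e_k\in J$, where $k\ge1$. Let the path begin with $(h,e_1)$ and end with $(h',e_k)$. Since $\hat H_Y\subset H_YK$ for each piece $Y$, the element $g=h^{-1}t_x^{-j}h'g_{e_k}$ is congruent modulo $K$ to the label of a path $e_1\gamma$ in $X$, where $\gamma$ does not traverse $e_1$ and ends at the terminal vertex of $e_k$. Slide the terminal point of $e_1$ along $\gamma$, and give the resulting edge the label $g$. This edge is null, so we obtain a cut carrier with the same pieces, the same cost and the same value of $|J|$. A lift of the new edge joins $\sigma$ to $\sigma'$ at $x$, and the claim follows from the first paragraph.

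By (1), the group $\langle m_x\rangle$ acts freely on the union of the closed edges of $\Sigma_x$. Since $\Stab_G(x)=\langle m_x\rangle$, distinct edges of $\Sigma_x/\langle m_x\rangle$ come from distinct edges in $J$. By the claim for (c), this quotient is a forest. Hence every reduced path in $\Sigma_x$ consists of lifts of distinct edges.

Now let $\tau\ne\tau'$ be linked at $x$, and join $\tau$ to some $t_x^j\tau'$ by a reduced path. If the path has positive length, then (2) follows from the claim for (b). Otherwise $\tau=t_x^j\tau'$ with $j\ne0$, and $t_x\notin\Stab(\tau)$. By Lemma \ref{lem:piece} and \eqref{eq:C}, we have $d_x(Z(\tau),Z(\tau'))\ge n_x-D\ge8$.
\end{proof}

A {\it chain} is a sequence $\tau_0,x_1,\tau_1,\dots,x_k,\tau_k$ in which $\tau_{i-1}$ and $\tau_i$ are linked at $x_i$. In a shortest chain between two tiles, we have $\tau_{i-1}\ne\tau_i$ and $x_i\ne x_{i+1}$.

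Let $Y_0$ be the piece containing the base point of $X$, and let $\TT$ be the set of tiles connected to $(Y_0,\hat H_{Y_0})$ by chains. Let $L<G$ be the stabiliser of $\TT$, and let $\bar Z$ be the closure in $\hat\CC$ of $Z=\bigcup_{\tau\in\TT}Z(\tau)$. The group $L$ contains the image of $\psi$, and so $G=KL$. It also contains $\Stab(\tau)$ for all $\tau\in\TT$, and $t_x$ for all $x\in Z$.

\begin{lemma}\label{lem:L}
We have $L=G$.
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{eq:global}
t_p\notin L\quad\Longrightarrow\quad p\notin\bar Z\ \text{ and }\ \diam\pi_p(\bar Z)\le D+2.
\end{equation}
If $t_p\notin L$, then $p\notin Z$. Let $x$ and $x'$ be distinct points of $Z$. Take a shortest chain $\tau_0,x_1,\dots,x_k,\tau_k$ with $x\in Z(\tau_0)$ and $x'\in Z(\tau_k)$. By Lemma \ref{lem:separate}(2), the sequence $x,x_1,\dots,x_k,x'$ satisfies the hypothesis of Lemma \ref{lem:zigzag}. Any two consecutive terms lie in a common set $Z(\tau_i)$. So $d_p(x,x')\le D+2$ by Lemma \ref{lem:piece}, and \eqref{eq:global} follows.

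Next, let $(x,y)$ be a low pair with $x\in\bar Z$, and put $x'=m_yx$. Then $(x',y)$ is low and $d_y(x,x')=1$. Hence $d_p(x,x')\le16$ for all $p\ne x,x'$. Since $G=KL$ and $\bar Z$ is $L$-invariant, the orbit $Kx'$ meets $\bar Z$. Choose $w\in Kx'\cap\bar Z$ with $s(x',w)$ minimal.

Suppose $w\ne x'$, and let $p$ be the point given by Lemma \ref{lem:shorten} for $x'$ and $w$. The minimality of $s(x',w)$ implies $t_p\notin L$. By \eqref{eq:global}, we have $p\ne x$ and
\[
\frac{Cr-2\pi}6\le d_p(x',w)\le d_p(x',x)+d_p(x,w)\le D+18.
\]
This contradicts \eqref{eq:C}. So $m_yx\in\bar Z$. By repeating the argument, we see that $m_y^jx\in\bar Z$ for all $j\ge0$, and therefore $y\in\bar Z$.

By Lemma \ref{lem:low}, it follows that $\PP\subset\bar Z$. So $L$ contains every $t_p$, by \eqref{eq:global}. Thus $K\subset L$, and $L=G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lifting}]
Let $\tau\in\TT$ and $x\in Z(\tau)$. By Lemma \ref{lem:L}, the tile $m_x\tau$ belongs to $\TT$. Suppose $m_x\tau\ne\tau$, and take a shortest chain $\tau=\tau_0,x_1,\dots,x_k,\tau_k=m_x\tau$. From the sequence $x,x_1,\dots,x_k,x$, delete the first term if $x=x_1$ and the last term if $x=x_k$. The resulting sequence begins and ends with $x$. By Lemmas \ref{lem:separate}(2) and \ref{lem:zigzag}(1), it must consist of a single term. So $\tau$ and $m_x\tau$ are linked at $x$. But $d_x(Z(\tau),Z(m_x\tau))\le1$, which contradicts Lemma \ref{lem:separate}(2).

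Thus $m_x\in\Stab(\tau)$ for all $\tau\in\TT$ and $x\in Z(\tau)$. Since $X$ is connected, Lemma \ref{lem:separate}(1) implies $J=\emptyset$. It follows that no tile of $\TT$ is linked to a different tile. So $\TT$ consists of the single tile $(X,\hat H_X)$, and $G=L=\hat H_X$. As $G$ is finitely generated, it is a root extension of $H_X=\psi(F_r)$. A suitable conjugate of $\psi$ is the required lift of $\varphi$.
\end{proof}

\section{Proof of the main theorems - the case of equality -}\label{sec:equality}

Let $\Gamma$ be a non-elementary Kleinian group with an epimorphism $\varphi:F_r\to\Gamma$. Drill all singular arcs of weight at least $Cr$, and let $n_1,\dots,n_k$ be their weights. By Theorem \ref{thm:lifting}, there are a lift $\psi$ of $\varphi$ and a strictly increasing sequence
\[
\psi(F_r)=H_0<H_1<\dots<H_l=G,
\]
in which each term is obtained from the previous one by a single step of a root extension. If $k=0$, we put $\EE=\OO$, $G=\Gamma$, $\psi=\varphi$ and $l=0$. In either case, Lemma \ref{lem:Bers} gives
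\begin{equation}\label{eq:chi}
-\chi(\Gamma)+\sum_{i=1}^k\frac1{n_i}=-\chi(\EE)\le r-1.
\end{equation}

To analyse the case of equality, we use the following three known results.

\begin{enumerate}
\item[(A)] Let $F$ be a finitely generated free group, and let $c\in F$ be a nontrivial element which is not a proper power. Then $F*_{c=u^e}\langle u\rangle$ embeds in a free $\QQ$-group, in which abelian subgroups are locally cyclic (Baumslag \cite{Baumslag}). Free $\QQ$-groups are residually torsion-free nilpotent (Jaikin-Zapirain \cite{Jaikin}).
\item[(B)] A homomorphism from a residually torsion-free nilpotent group is injective if it induces an isomorphism on $H_1(\,\cdot\,;\QQ)$ and an epimorphism on $H_2(\,\cdot\,;\QQ)$ (Stallings \cite[Theorem 7.3]{Stallings}).
\item[(C)] Let $A$ and $B$ be geometrically finite subgroups of a Kleinian group which does not contain $\ZZ^2$. Then their limit sets satisfy $\Lambda(A)\cap\Lambda(B)=\Lambda(A\cap B)$ (Susskind and Swarup \cite{SS}).
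\end{enumerate}

\begin{lemma}\label{lem:equality}
Suppose $-\chi(\EE)=r-1$. Then $\psi$ is injective, and every $H_i$ is free of rank $r$. Moreover, for $i<l$, there is a basis $(u,a_2,\dots,a_r)$ of $H_{i+1}$ with the following properties.
\begin{enumerate}
\item $u$ is a power of a meridian.
\item $(u^e,a_2,\dots,a_r)$ is a basis of $H_i$ for some $e\ge2$.
\item The images of $u$ and $u^e$ generate the same subgroup of $\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:Bers}, $\partial\EE$ has no cone points. So $\chi(|\EE|)=\frac12\chi(\partial\EE)=1-r$. Put $\pi=\pi_1(|\EE|)$. Since $G$ is obtained from $\psi(F_r)$ by adjoining roots, the map $H_1(F_r;\QQ)\to H_1(\pi;\QQ)$ is surjective. It follows that $b_1(|\EE|)=r$ and $b_2(|\EE|)=0$, and hence $H_2(\pi;\QQ)=0$. By (B), the composition $F_r\to G\to\pi$ is injective, and so is $\psi$.

Suppose that $H_i$ is free of rank $r$ and that $H_{i+1}=\langle H_i,t_p\rangle$. Write $H_i\cap\langle m_p\rangle=\langle c\rangle$ and $\langle c,t_p\rangle=\langle u\rangle$, with $c=u^e$ and $e\ge2$. Then (1) and (3) hold. The element $c$ is not a proper power in $H_i$, because its centraliser in $G$ is $\langle m_p\rangle$. The group $H_i*_{c=u^e}\langle u\rangle$ has first Betti number $r$, and its first rational homology maps onto $H_1(\pi;\QQ)$. By (A) and (B), this group injects into $\pi$. Hence
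\[
H_{i+1}=H_i*_{c=u^e}\langle u\rangle.
\]

It remains to show that $c$ belongs to a basis of $H_i$. If not, the smallest free factor $F$ of $H_i$ containing $c$ has rank at least $2$. Its limit set $\Lambda$ is connected. For otherwise, the loop theorem would give a compressing disc for the conformal boundary of $\HH^3/F$, and the parabolic element $c$ would lie in a proper free factor of $F$. In the amalgamated product, we have $F\cap uFu^{-1}=\langle c\rangle$. So $\Lambda\cap u\Lambda=\{p\}$, by (A) and (C).

Normalise so that $p=\infty$ and $u(z)=z+1$. Since $F$ is geometrically finite, $\Lambda-\{\infty\}$ has compact image $W$ in the cylinder $\CC/e\ZZ$. Moreover, $W$ is disjoint from $W+1$. Cover $W$ by finitely many closed discs, so small that their union $N$ is disjoint from $N+1$. Since $\Lambda$ is connected, every component of $\Lambda-\{\infty\}$ is unbounded. So some component $N_0$ of $N$ contains an essential loop of the cylinder. Each of the disjoint connected sets $N_0$ and $N_0+1$ separates the two ends of the cylinder. Hence one of them separates the other from the upper end. This is impossible, because they attain the same maximal height.
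\end{proof}

\begin{proof}[Proof of Theorem \ref{main-Bers}]
The inequality is \eqref{eq:chi}. Equality clearly holds if $\EE$ is a handlebody of genus $r$. Conversely, suppose that equality holds. Then $G$ is free of rank $r$, by Lemma \ref{lem:equality}. In particular $G$ is torsion-free, and so $\EE$ is a manifold. It is compact, orientable and irreducible, and hence it is a handlebody of genus $r$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
In each case, we show that equality holds in \eqref{eq:chi}.

(1) Since $\partial\EE$ is a closed orientable surface without cone points, $-\chi(\EE)$ is an integer. It is at least $-\chi(\Gamma)>r-2$.

(2) The singular set has no vertices, so every cone point of $\partial\EE$ has order less than $Cr$. Thus $2\,(Cr)!\,\chi(\EE)$ is an integer, and we may take $\epsilon_r=2\pi/(Cr)!$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
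The if part is clear. For the converse, note that the singular set has no vertices, because every vertex is incident to an edge of weight $2$. Since $\Gamma$ has infinite covolume, we have $-\chi(\Gamma)>0$. So Corollary \ref{cor}(1) applies with $r=2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-tuples}]
Let $\varphi$ be the epimorphism determined by the given tuple. Here $\EE=V$, and so Lemma \ref{lem:equality} applies. Any two bases of $H_i$ are related by Nielsen moves. The bases of $H_i$ and $H_{i+1}$ given by the lemma project to tuples which are related by a power move. This proves (1). If $l\ge1$, then the lemma with $i=l-1$ shows that a meridian, that is, a conjugate of some $c_j^{\pm1}$, belongs to a basis of $G=\pi_1(V)$. So, under the hypothesis of (2), we have $l=0$, and the given tuple is the image of a basis of $\pi_1(V)$.
\end{proof}

\end{document}
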